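\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\vv}{\vec{v}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pt}[1]{\par\vspace{6pt}{\bf (#1)}}

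\begin{document}

\title[The sharp form of Fujita's very ampleness conjecture]
{A counterexample to the sharp form of Fujita's very ampleness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$.
  Fujita conjectured that $K_X+(n+2)L$ is very ample, and that $K_X+(n+1)L$
  is already very ample unless $L^n=1$. We disprove the second assertion
  over $\C$. We construct a smooth projective threefold carrying ample line
  bundles $L$, with $L^3$ arbitrarily large, for which $|K_X+4L|$ fails to
  separate a tangent direction.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\subsection*{Contents}

\begin{enumerate}
  \item[0.] Introduction
  \item[1.] An orbifold of binary quartics
  \item[2.] A covering of degree 9600
  \item[3.] Construction of the threefold
  \item[4.] A tangent direction which is not separated
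\end{enumerate}

\subsection*{Notations}

\begin{tabbing}
99\=9999999999999\=9999999999999999999999999999\kill
  \>$\mu_d$            \> the group of $d$-th roots of unity; $\mu=\mu_{240}$ \\
  \>$\Gamma$           \> the binary icosahedral group, of order $120$ \\
  \>$G_z$              \> the stabilizer of a point $z$ in a group $G$ \\
  \>$\PP(W)$           \> the space of lines in a vector space $W$ \\
  \>$\adj C$           \> the adjugate of a $2\times2$ matrix $C$ \\
  \>$\varepsilon(A,p)$ \> the Seshadri constant of $A$ at $p$ \\
\end{tabbing}


\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, with an ample
line bundle $L$. There are two basic questions about the adjoint systems
of $L$:
\emph{
  \begin{enumerate}
    \item[(1)] For which $m$ is $|K_X+mL|$ base-point-free?
    \item[(2)] For which $m$ is it very ample?
  \end{enumerate}
}
Fujita predicted answers which depend only on $n$ (\cite{f1}). We quote them in
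the form which he gave in \cite[(0.1), (0.2)]{f3}.

\vspace{4pt}

{\bf Conjecture A.} \emph{$K_X+mL$ is globally generated for $m\geq n+1$.
Moreover, $K_X+nL$ is globally generated unless $L^n=1$.}

\vspace{4pt}

{\bf Conjecture B.} \emph{$K_X+mL$ is very ample for $m\geq n+2$. Moreover,
$K_X+(n+1)L$ is very ample unless $L^n=1$.}

\vspace{6pt}

On surfaces both conjectures follow from Reider's theorem (\cite{rei}). On
threefolds Conjecture A is due to Ein and Lazarsfeld (\cite{el}) and to Fujita
(\cite{f2}). Its first assertion was proved in dimension 4 by Kawamata
(\cite{kaw}) and in dimension 5 by Ye and Zhu (\cite{yz}). After a sequence of
general bounds (among them \cite{as}, \cite{gl}, \cite{han}), a proof of that
assertion in all dimensions has appeared in the preprint \cite{oai}.

Much less is known about Conjecture B. On a threefold, $|K_X+mL|$ separates
distinct points for $m\geq6$ by \cite{f3}, and for $m\geq5$ by \cite{gl}. The
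difficulty lies in the tangent directions. Ma\c{s}ek (\cite{mas}) gave criteria
for separating them by adjoints of $\mathbb{Q}$-divisors on surfaces, as a step
towards dimension 3. Siu has announced a proof of very ampleness with a weaker
bound (\cite{siu}). In the negative direction, Fujita's conjectures fail in
positive characteristic (\cite{gzz}), and Mukai's extension of them to syzygies
has recently been disproved (\cite{cp}). We know of no earlier counterexample
over $\C$ to any of the four assertions quoted above.

\vspace{6pt}

Our main result shows that the last of the four is false.

\begin{Theorem}
  There exist a smooth connected projective threefold $X$ over $\C$, a
  surjective morphism $\pi:X\to\PP^1$, a $\pi$-ample line bundle $L$ on $X$, a
  point $x\in X$ and a nonzero vector $\vv\in T_xX$ with the following property.
  If a section of $K_X+4L$, defined over a Zariski neighborhood of $\pi(x)$,
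  vanishes at $x$, then its derivative along $\vv$ vanishes too.
\end{Theorem}

This property is unaffected when a multiple of $\pi^*\Ocal(1)$ is added to $L$.
Adding a large multiple, we get:

\begin{Corollary}
  The threefold $X$ carries ample line bundles $L$, with $L^3$ arbitrarily
  large, such that $K_X+4L$ is not very ample. Thus the second assertion of
  Conjecture B fails for $n=3$, and it cannot be repaired by excluding finitely
  many values of $L^3$.
\end{Corollary}

We do \emph{not} settle the first assertion of Conjecture B, which for
threefolds concerns $K_X+5L$. Our construction is also special to dimension 3.

\vspace{6pt}

The idea is as follows. We consider a one-parameter family of complete
intersections of degrees $80$ and $120$ in $\PP(80,60,40,20,24)$, viewed as a
smooth three-dimensional Deligne--Mumford stack. On the fibers we have
$K=\Ocal(-24)$, so $K+\Ocal(4)=\Ocal(-20)$ has no sections. At one point of the
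stack the local group has order $9600$, and there is a local coordinate $h$ of
degree $-20$. Suppose that a smooth \emph{variety} covers the stack with degree
exactly $9600$, the least degree possible. Then only one of its points lies over
the special point. The trace of any section of $K+4L$ is zero, and at that one
point this says that the derivative of the section with respect to $h$ is zero.

Most of the work goes into constructing the covering. Our construction has
finitely many bad points, which lie away from the special fiber. To resolve them
without losing ampleness, we also make the special fiber a multiple fiber of
high multiplicity.

Several ingredients are classical. Obtaining Cayley--Bacharach relations from
traces and residues is an old method (see \cite{gh}). Putting the interesting
geometry in one fiber, and then adding many fibers to $L$, comes from Miranda's
examples of small Seshadri constants (\cite[Example 5.2.1]{laz}). Coverings which
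extract roots of line bundles were introduced by Bloch and Gieseker (\cite{bg}).
Smooth finite coverings of stacks were constructed by Kresch and Vistoli
(\cite{kv}), without the control of the degree that we need. The quadric of
binary quartics used in \S1 is one of the $\SL_2$-threefolds of Mukai and
Umemura (\cite{mu}).

\vspace{6pt}

In \S1 we describe the cone over the stack and its stabilizers. In \S2 we
construct the covering, in a universal form which depends on parameters. In \S3
we specialize the parameters and obtain $X$ and $L$, and in \S4 we carry out the
trace argument. Theorem 1 is the combination of Proposition 4 in \S3 with
Proposition 5 in \S4.


\section{An orbifold of binary quartics}

{\bf (1.1)} The invariants of the binary quartic
$\sum\binom4i a_i\xi_0^{4-i}\xi_1^i$ are
\begin{align*}
  I&=a_0a_4-4a_1a_3+3a_2^2,\\
  J&=a_0a_2a_4+2a_1a_2a_3-a_2^3-a_0a_3^2-a_1^2a_4 .
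\end{align*}
Consider the four-dimensional quasi-affine variety
\[
  R=\{\,(a_0,\dots,a_4,f)\in\C^6 \mid I=0,\ f^5=J,\ (a_0,a_1,a_2,a_3)\neq0\,\}.
\]
It has two gradings, which we call \emph{degree} and \emph{weight}:
\[
  \deg a_i=20(4-i),\quad \deg f=24;\qquad \wt a_i=9-2i,\quad \wt f=3.
\]
Let $\Lambda$ and $\Lambda'$ be the corresponding copies of $\C^*$. Every
stabilizer in $\Lambda$ is contained in $\mu=\mu_{240}\subset\Lambda$, and
$\mu_4$ acts trivially.

The fibers of $a_4:R\to\C$ have pure dimension 3. The quotient of each fiber by
$\Lambda$ is a connected projective surface in $\PP(80,60,40,20,24)$. The group
$\Lambda'$ permutes the fibers over $\C\setminus\{0\}$ transitively.

The derivation
\[
  \partial=\sum_{i=1}^4 i\,a_{i-1}\frac{\partial}{\partial a_i}
\]
annihilates $I$ and $J$. It is therefore a vector field on $R$, homogeneous for
both gradings, of degree $20$.

\pt{1.2} We determine the singularities of $R$. Where $a_0\neq0$, put
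\[
  h=a_1/a_0 .
\]
Since $\partial h=1$, this open set is the product of the $h$-line with the slice
$a_1=0$. On the slice $a_4=-3a_2^2/a_0$, and the remaining equation is
\[
  f^5+4a_2^3+a_0a_3^2=0 .
\]
Thus along the surface $\ell=\{a_i=a_0h^i,\ f=0\}$ the variety $R$ is locally the
product of $\C^2$ with the $E_8$ singularity $\C^2/\Gamma$. It is smooth at the
other points where $a_0\neq0$.

If $a_0=0$ and $a_1\neq0$, the Jacobian of $(I,J)$ with respect to $(a_3,a_4)$ is
$4a_1^3$. If $a_0=a_1=0$, then $a_2=0$ and $a_3\neq0$, and the Jacobian with
respect to $(a_1,a_0)$ is $4a_3^3$. So $R$ is smooth outside $\ell$.

Let $\Rcal$ be the orbifold (smooth Deligne--Mumford stack) attached to these
quotient singularities. The map $\Rcal\to R$ is an isomorphism outside $\ell$,
and the local group along $\ell$ is $\Gamma$. Group actions and vector fields on
$R$ lift to $\Rcal$.

\pt{1.3} Let $\vartheta$ be the vector field which generates $\Lambda$. Then
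$\vartheta$ and $\partial$ are independent at every point of $\Rcal$. Indeed, if
$i\leq3$ is the first index with $a_i\neq0$, then $\vartheta a_i\neq0$,
$\partial a_i=0$ and $\partial a_{i+1}\neq0$. Hence
\[
  \Vcal=T_{\Rcal}/\langle\vartheta,\partial\rangle
\]
is a $\Lambda\times\Lambda'$-equivariant vector bundle of rank 2. Along $\ell$,
the group $\Gamma$ acts on its fibers by the defining representation
$\Gamma\subset\SL_2$.

Let $V=\C^2$, and let $Z_0$ be the bundle of frames of $\Vcal$. As $\Gamma$ acts
faithfully on $\Vcal$, this is a smooth variety, affine over $R$, and
$\Rcal=[Z_0/\GL(V)]$. Put
\[
  G=\GL(V)\times\mu .
\]
The subgroup $\mu_4\subset G$ acts trivially on $Z_0$. Let $z\in Z_0$ lie over
$r\in R$. The projection $G_z\to\mu$ has as its image the stabilizer of $r$ in
$\mu$. Its kernel is $\Gamma$ if $r\in\ell$, and is trivial otherwise.

\pt{1.4} The elements of $\mu$ of orders $5$, $3$, $8$ have as their fixed loci
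in $R$, respectively,
\[
  \{f=0\},\qquad \ell_3=\{a_0=a_2=a_3=0\},\qquad \ell_8=\{a_1=a_3=0\}.
\]
In every fiber of $a_4$, the first locus has codimension 1, while $\ell$,
$\ell_3$ and $\ell_8$ have codimension 2. Note that $\ell\cap\ell_3=\emptyset$.

\vspace{4pt}

{\bf (1.4.1) Claim:} If $z$ does not lie over $\ell$, then an element of $G_z$ of
order $3$ or $5$ acts nontrivially on $\PP(V)$.

\vspace{4pt}

\emph{Proof of (1.4.1):} An element of order 5 fixes a divisor in $R$, and it
preserves $\vartheta$ and $\partial$. So exactly one of its two eigenvalues on
$\Vcal$ is equal to 1.

At a point of $\ell_3$, the functions $a_0,a_1,a_2,f$ are local coordinates, by
(1.2). The fiber of $\Vcal$ there has the basis
$\partial/\partial a_0,\ \partial/\partial f$, and $80\not\equiv24\pmod 3$. \qed


\section{A covering of degree 9600}

{\bf (2.1)} We will enlarge $R$ to $U=R\times\C^q$. The coordinates
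$c_1,\dots,c_q$ on $\C^q$ are called \emph{parameters}. The torus
\[
  \TT=\Lambda\times\Lambda'\times(\C^*)^4
\]
will act on $R$ through its first two factors, and on $\C^q$ diagonally. We allow
$\Lambda'$ to be replaced by a finite covering. We require:

\vspace{4pt}

{\bf (2.1.1)} The degree of each $c_j$ is divisible by $240$. Its weight under
$(\C^*)^4$ is a nonzero vector whose last nonzero entry is positive.

\vspace{4pt}

\emph{Definition.} A constructible subset of $U$ is {\bf negligible} if it has
codimension at least 3 in every fiber of $a_4:U\to\C$.

\vspace{4pt}

The closure of a negligible set is negligible. Indeed, an irreducible closed set
either lies in one fiber, or meets each fiber in a divisor (possibly empty).

\begin{Proposition}
  There exist $U$ and an action of $\TT$ as above, a closed invariant negligible
  set $N\subset U$, a smooth variety $M$ with an action of $\TT$, and an
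  equivariant finite flat morphism
  \[
    M\lra(\Rcal\times\C^q)\setminus N
  \]
  of degree $9600$, such that $\Lambda$ acts freely on $M$.
\end{Proposition}

\noindent{\bf Proof of Proposition 3.}

\pt{2.2} We construct a tower of $\GL(V)\times\TT$-equivariant finite coverings
of smooth varieties,
\[
  Z_4\lra Z_3\lra Z_2\lra Z_1\lra Z_0,
\]
of degrees $4$, $30$, $16$, $5$ (from left to right), such that $G$ acts freely
on $Z_4$. Then $M=Z_4/\GL(V)$ has the required properties. Flatness is automatic,
by smoothness.

At each step we first multiply the varieties already constructed by a space of
new parameters. We then \emph{discard} certain invariant negligible sets; that
is, we remove everything which lies over the closures of their images in $U$. The
set $N$ is the union of these closures. We keep the same notation after both
operations.

\vspace{4pt}

{\bf (2.2.1)} Parameters will be introduced in the following way. Let $E$ be an
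equivariant vector bundle on $Z=Z_i$, and let $d$ be an integer. The
$\GL(V)$-invariant local sections of $E$ of degree congruent to $d$ modulo $240$
form a coherent sheaf on the quasi-affine variety $Z/G$. This sheaf is generated
by finitely many $\TT$-homogeneous global sections $\xi_j$. Adjoin parameters
$c_j$ of degrees $d-\deg\xi_j$. We call $\sum c_j\xi_j$ a
{\bf universal section} of $E$ of degree $d$. Different universal sections always
use disjoint sets of parameters.

The orbit of a point $z\in Z$ is closed in a $G$-stable affine neighborhood, and
$G$ is reductive, so equivariant sections on the orbit extend. Therefore
\emph{as the $c_j$ vary, the universal section takes at $z$ every value which is
compatible with the action of $G_z$.} If $G_z$ imposes no condition, we say that
the section is {\bf free} at $z$. In that case its components, together with local
coordinates on $Z$, form part of a system of local coordinates on the product of
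$Z$ with the parameter space.

\vspace{4pt}

{\bf (2.2.2)} The word ``degree'' always refers to $\Lambda$; for a homogeneous
form on a vector space we speak of its \emph{order}. In the $i$-th step we specify
the degrees of the new sections, and also their weights under the $i$-th factor
of $(\C^*)^4$, which we call their \emph{new weights}. The new weights are
positive. The $i$-th factor acts trivially on everything constructed earlier, so
(2.1.1) holds. The weights under $\Lambda'$ and under the earlier factors are
chosen in any way that makes the displayed equations homogeneous. They may be
rational; at the end we clear denominators by a finite covering of
$\Lambda'\times(\C^*)^4$.

\pt{2.3} \emph{First step.} Adjoin one parameter $c$, of degree $240$ and new
weight 1, and define $Z_1$ by
\[
  s^5=c,\qquad \deg s=48 .
\]
Thus $Z_1\cong Z_0\times\C$. Call $z\in Z_1$ \emph{special} if $G_z\neq\mu_4$. A
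special point lies over $\ell\cup\ell_3\cup\ell_8$, or in $\{f=s=0\}$. Hence the
special points have codimension at least 2 in every fiber of $a_4$.

\pt{2.4} \emph{Second step.} The equation $I=0$ says that
\[
  \det\alpha=a_0a_4,\qquad\text{where }
  \alpha=\begin{pmatrix}2a_1&\sqrt3\,a_2\\ \sqrt3\,a_2&2a_3\end{pmatrix}.
\]
Let $B$ be a $2\times2$ matrix, and $C$ a symmetric $2\times2$ matrix, whose
entries are universal functions, of new weights 1 and 2 respectively, and of
degrees
\[
  \deg B=\begin{pmatrix}0&100\\20&120\end{pmatrix},\qquad
  \deg C=\begin{pmatrix}-20&80\\80&180\end{pmatrix}.
\]
Put $\Sigma=a_0C+B^{\mathsf T}\alpha B$. The entries
$\Sigma_{11},\Sigma_{12},\Sigma_{22}$ have degrees $60,160,260$. We have
$\det\Sigma=a_0\delta$, where
\[
  \delta=a_0\det C+\tr\big(\adj(C)\,B^{\mathsf T}\alpha B\big)+a_4(\det B)^2
\]
has degree $240$. Define $Z_2$ by
\[
  t^{16}=\delta,\qquad \deg t=15 .
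\]

Over no point of $Z_1$ does $\delta$ vanish identically in the new parameters. To
see this, note that one of $a_0,a_1,a_3$ is nonzero. The order of the stabilizer
in $\mu$ then divides $80$, $60$ or $20$, respectively. By (2.2.1) we may give
arbitrary values to $C_{12}$, respectively to $B_{11}$ and $C_{22}$, respectively
to $B_{21}$ and $C_{22}$, and set the other entries equal to zero. This gives
\[
  \delta=-a_0C_{12}^2,\qquad \delta=2a_1B_{11}^2C_{22},\qquad
  \delta=2a_3B_{21}^2C_{22}
\]
in the three cases. Hence $\{\delta=0\}$ has codimension 1 in every fiber of
$a_4$, and its part lying over special points is negligible. We discard that
part. On the rest of $\{\delta=0\}$, the matrices $B$ and $C$ are free.

There the locus $\{\Sigma=0\}$ is negligible. This is clear where $a_0\neq0$,
since $C$ has three free entries. On the divisor $a_0=0$ we have
$\alpha=\beta\beta^{\mathsf T}$ for a vector $\beta\neq0$, and $\Sigma=0$ means
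$B^{\mathsf T}\beta=0$, which is two more conditions. Discard this locus as well.
The differential of $\delta$ in the direction of $C$ is $\tr(\adj(\Sigma)\,dC)$,
so $\{\delta=0\}$ is now smooth. Finally, discard the part of $\{s=0\}$ which
lies over $\ell\cup\ell_3$.

Thus $Z_2$ is smooth, and $T=\{t=0\}$ is a smooth divisor. The stabilizers are as
follows.

\vspace{4pt}

{\bf (2.4.1)} Along $T$ we have $G_z=\mu_4$, and $\Sigma$ has rank exactly one.

\vspace{4pt}

{\bf (2.4.2)} Outside $T$ the image of $G_z$ in $\mu$ is contained in
$\mu_{15}$. Over $\ell$ we have $G_z=\Gamma\subset\SL(V)$. Elsewhere $G_z$ has
order $1$, $3$ or $5$. The points outside $T$ with $G_z\neq1$ have codimension at
least 2 in every fiber of $a_4$.

\pt{2.5} \emph{Third step.} Let $W=\Sym^2V\otimes(\det V)^{-1}$. The group
$\GL(V)$ acts on $W$ through $\mathrm{PGL}(V)=\SO(W)$, so we may identify
$\bigwedge^2W^*$ with $W$. Choose universal linear forms
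$\varphi',\varphi'',\eta$ on $W$, of degrees $0,-100,60$ and of new weight 1.
Choose also universal forms $g_1,g_2$ on $W$, of orders $2$ and $15$, of degree
$0$, and of new weights $2$ and $15$. Write
\[
  \Sigma(\varphi',\varphi'')=
  \Sigma_{11}\varphi'^2+2\Sigma_{12}\varphi'\varphi''+\Sigma_{22}\varphi''^2,
\]
and consider in $Z_2\times\PP(W)$ the equations
\begin{equation*}
  F_1=\Sigma(\varphi',\varphi'')+t^4g_1=0,\qquad
  F_2=\eta^{15}+t^{60}g_2=0. \tag{2.5.1}
\end{equation*}
Let $Z_3$ be the normalization of the closure of the set of solutions with
$t\neq0$.

Consider first a point $z\notin T$. If $G_z=1$, then $F_1$ and $F_2$ are free, so
the variety (2.5.1) is smooth. It is finite of degree 30 over $Z_2$, except where
$F_1$ and $F_2$ vanish on a common curve. That is a condition of codimension
greater than 3, and we discard it.

If $G_z\neq1$, then by (2.4.2) and (1.4.1) the image of $G_z$ in $\SO(W)$ is an
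icosahedral group, or a subgroup of order 3 or 5 of such a group. The icosahedral
group has an invariant form of order 2, and one of order 15 whose zero locus
consists of the lines fixed pointwise by its 15 involutions. These two curves meet
transversally in 30 points, which form one orbit (\cite{kle}). The stabilizer of
each point has order 2, and acts by $-1$ on the corresponding line in $W$.

Taking $\varphi'=\varphi''=\eta=0$, we can make $F_1$ and $F_2$ equal to these
invariants at $z$. The values of the new parameters for which (2.5.1) has 30
distinct solutions over $z$ therefore form a nonempty open set. This set is
connected, so the action of $G_z$ on the 30 points is the same throughout it. By
(2.4.2) the remaining values form a negligible set, which we discard. The
covering is then \'etale over $z$. We conclude:

\vspace{4pt}

{\bf (2.5.2)} Where $t\neq0$, the variety $Z_3$ is smooth, and $G$ acts freely on
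it except over $\ell$. Over $\ell$ the stabilizer is generated by an element
conjugate to $\mathrm{diag}(i,-i)\in\SL(V)$, which acts by $-1$ on
$\Ocal(1)=\Ocal_{\PP(W)}(1)$.

\pt{2.6} Now we work near a point of $T$. There the five universal forms are
free, since their degrees are divisible by 4. By (2.4.1) a diagonal entry $e$ of
$\Sigma$ is a unit. Completing the square and using $\det\Sigma=a_0t^{16}$, we get
\[
  \Sigma(\varphi',\varphi'')\equiv e\,\varphi^2\pmod{t^{16}}
\]
for a free linear form $\varphi$. Hence $F_1=e\varphi^2+t^4g_1'$, with
$g_1'\equiv g_1\pmod{t^{12}}$. The forms $\varphi$ and $\eta$ are dependent in
codimension 2 in $T$; we discard this set.

Complete $\varphi,\eta$ to a coordinate system $(w_0,\varphi,\eta)$ on $W$, with
$w_0$ a constant linear form. Near $T$, all solutions of (2.5.1) lie in the chart
$w_0=1$. Substituting
\begin{equation*}
  w=(w_0,\varphi,\eta)=(1,\ t^2u,\ t^4u'), \tag{2.6.1}
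\end{equation*}
we obtain the equations
\begin{equation*}
  e\,u^2+g_1'(w)=0,\qquad u'^{\,15}+g_2(w)=0. \tag{2.6.2}
\end{equation*}
They define a scheme which is finite over (2.5.1) and equal to it where $t\neq0$.
Along $t=0$ they can be solved for the coefficients of $w_0^2$ in $g_1$ and of
$w_0^{15}$ in $g_2$. So this scheme is smooth there, with $t$ a local coordinate,
and it is $Z_3$. A generator of $\mu_4$ sends $(u,u')$ to $(-u,u')$. Hence:

\vspace{4pt}

{\bf (2.6.3)} $Z_3$ is smooth and finite over $Z_2$. Along the divisor
$T_3=\{t=0\}\subset Z_3$, the stabilizer is $\mu_2$ if $u\neq0$, and $\mu_4$ if
$u=0$. The locus $t=u=0$ has codimension 2 in every fiber of $a_4$.

\vspace{4pt}

We will also need the tensor
\[
  \zeta=\Sigma(\varphi'\wedge\eta,\ \varphi''\wedge\eta)\in\Sym^2W,
  \qquad\deg\zeta=180 .
\]
Near $T$ we have $\zeta\equiv e(\varphi\wedge\eta)^2\pmod{t^{16}}$, and
$\varphi\wedge\eta$ is a unit multiple of the vector $(1,0,0)$. By (2.6.1), near
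$T_3$ there is a unit $e'$ such that
\begin{equation*}
  \zeta\equiv e'\,w^2\pmod{t^2}. \tag{2.6.4}
\end{equation*}

\pt{2.7} \emph{Fourth step.} Let $Q=V\oplus\C$, with coordinates $v_1,v_2$ of
degree $0$ on $V$, and $v_3$ of degree $2$ on $\C$. Choose the following universal
sections on $Z_3$:
\begin{enumerate}
  \item[(i)] a linear form $\psi$ on $Q$, of degree $90$;
  \item[(ii)] a linear map $\Psi:Q\to W^*$, of degree $0$;
  \item[(iii)] a quadratic form $g_3$ on $Q$, of degree $150$;
  \item[(iv)] a quadratic form $g_4$ on $Q$ with values in $\Ocal(1)$, of degree
     $60$.
\end{enumerate}
Their new weights are $1,1,2,2$. Let $\psi'$ be the composite of $\Psi$ with
$W^*\to\Ocal(1)$. Regard $\zeta$ as a quadratic form on $W^*$, and consider in
$Z_3\times\PP(Q)$ the two conics
\begin{equation*}
  F_3=\psi^2+\zeta(\Psi)+t^2g_3=0,\qquad F_4=\psi\psi'+t^2g_4=0. \tag{2.7.1}
\end{equation*}
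Let $Z_4$ be the normalization of the closure of the set of solutions with
$t\neq0$.

For $t\neq0$ we argue as in (2.5). Where the stabilizer is trivial the conics are
free, so $Z_4$ is smooth; they have a common component in codimension 4, and we
discard that locus. Over $\ell$, by (2.5.2), we can arrange in a suitable basis of
$V$ that
\[
  F_3=v_1v_2-v_3^2,\qquad F_4=v_1^2-v_2^2 .
\]
These conics meet in the four points $(i^j:i^{-j}:1)$, which form a free orbit of
the stabilizer. So, after discarding a negligible set, $Z_4$ is smooth and finite
over $Z_3\setminus T_3$, and $G$ acts freely there.

\pt{2.8} Finally we work near $T_3$, and trivialize $\Ocal(1)$ by $w_0$. By
(2.6.4),
\[
  F_3=\psi^2+e'\psi'^2+t^2g_3',
\]
where $g_3'-g_3$ does not involve the parameters of $g_3$ or $g_4$.

At a point with stabilizer $\mu_2$ the sections (i)--(iv) are free, because all
the degrees involved are even. There $\psi$ and $\psi'$ are dependent in
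codimension 2 in $T_3$. At a point with stabilizer $\mu_4$, the form $\psi$ is an
arbitrary multiple of $v_3$, and $\psi'$ is an arbitrary linear form in
$v_1,v_2$. So they are independent for general values of the new parameters. By
(2.6.3), the subset of $T_3$ where they are dependent is negligible, and we
discard it.

Complete $\psi,\psi'$ to a coordinate system on $Q$ by one of the $v_j$. Near
$T_3$, all solutions of (2.7.1) lie in the chart $v_j=1$. Substituting
$v=(v_j,\psi,\psi')=(1,tu_1,tu_2)$, we obtain
\begin{equation*}
  u_1^2+e'u_2^2+g_3'(v)=0,\qquad u_1u_2+g_4(v)=0. \tag{2.8.1}
\end{equation*}
The forms $u_1^2+e'u_2^2$ and $u_1u_2$ have no common factor. So (2.8.1) defines a
scheme which is finite over (2.7.1) and equal to it where $t\neq0$. Let
$\gamma_3$ and $\gamma_4$ be the values of $g_3'$ and $g_4$ at $(1,0,0)$.

Since $\deg t$ is odd, the element $-1\in\mu_4$ sends $(u_1,u_2)$ to
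$(-u_1,-u_2)$. Every nontrivial subgroup of $\mu_4$ contains $-1$. Hence a point
of (2.8.1) over $T_3$ has trivial stabilizer unless $u_1=u_2=0$, and this can
happen only if $\gamma_3=\gamma_4=0$. There are two cases.

\vspace{4pt}

{\bf (2.8.2)} \emph{The stabilizer on $Z_3$ is $\mu_2$.} Then $\gamma_3$ and
$\gamma_4$ are free, and (2.8.1) can be solved for them. So the scheme (2.8.1) is
smooth, with $t$ a local coordinate. The locus $\gamma_3=\gamma_4=0$ has
codimension 2 in $T_3$, and we discard it.

\vspace{4pt}

{\bf (2.8.3)} \emph{The stabilizer on $Z_3$ is $\mu_4$.} Then the point
$\psi=\psi'=0$ lies in $\PP(V)$. Since $\deg g_4$ is divisible by 4, the value
$\gamma_4$ is arbitrary, independently of $\gamma_3$. The equation
$\gamma_3^2=4e'\gamma_4^2$ is therefore one more condition on the locus $t=u=0$.
By (2.6.3) it defines a negligible set, which we discard. Over the remaining
points (2.8.1) has four distinct nonzero solutions, and is \'etale over $Z_3$.

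\vspace{4pt}

In both cases (2.8.1) is $Z_4$, it is smooth, and $G$ acts freely on it.
Proposition 3 is proved. \qed

\begin{Remark}
  The delicate point is (2.8.3). It depends on the congruence
  $\deg\zeta\equiv4\pmod8$. If $\deg\zeta$ were divisible by 8, then $\gamma_3$
  and $\gamma_4$ would both be forced to vanish at the fixed points of $\mu_4$.
  This is why $T$ was cut out by a symmetric determinant, using the equation
  $I=0$, rather than by a general function. The use of symmetric determinants to
  produce square roots of line bundles is classical; see \cite{cat}.
\end{Remark}


\section{Construction of the threefold}

{\bf (3.1)} We first extend $M/\mu$ over $N$. It is important that this is done
once and for all, before the integer $k$ of (3.2) is chosen.

The variety $M/\mu$ is smooth, and finite over $(U\setminus N)/\mu$. Take the
normalization of $U/\mu$ in it, and resolve the singularities by blowing up
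invariant centers (\cite[Ch.~3]{kol}). We get a smooth $\TT$-variety
$\widetilde M$, projective over $U/\mu$, which contains $M/\mu$ as a dense open
set. It carries a relatively ample invariant divisor supported over $N$. Every
divisor lying over $N$ is exceptional.

The functions of degree congruent to 1 modulo $240$ form a line bundle $\Lcal$ on
$M/\mu$, and multiplication trivializes $\Lcal^{240}$. Extend $\Lcal$ to an
equivariant line bundle $\widetilde\Lcal$ on $\widetilde M$. Then
\[
  \widetilde\Lcal^{\,240}=\Ocal(-D)
\]
for an invariant divisor $D$ supported over $N$. After twisting $\widetilde\Lcal$
by a multiple of the relatively ample divisor, we may assume that $-D$ is
relatively ample. Then $D$ is effective, by the negativity lemma. Let $\I$ be the
ideal of the reduced subscheme $N/\mu$, and fix an integer $\kappa>0$ with
\begin{equation*}
  \I^{\kappa}\cdot\Ocal_{\widetilde M}\subset\Ocal(-D). \tag{3.1.1}
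\end{equation*}

Let $\Phi_0$ be the surface $\{a_4=1\}/\Lambda$, and let $A$ be the ample line
bundle $\Ocal(240)$ on it. Since a multiple of $A$ is very ample, there is an
$\varepsilon_0>0$ with $\varepsilon(A,p)\geq\varepsilon_0$ for all $p\in\Phi_0$.

\pt{3.2} Let $n_0$ be the weight of $a_4$ under $\Lambda'$, after the finite
covering made in (2.2.2). We may assume that $30$ divides $n_0$. Choose $j$ so
large that the integers $k_1=jn_0+1$ and $k_2=jn_0-1$ satisfy
\begin{equation*}
  k_2\,\varepsilon_0>2\kappa . \tag{3.2.1}
\end{equation*}
Put $k=k_1k_2$. Then $k_1$ and $k_2$ are coprime, $k$ is prime to $30$, and $n_0$
divides $k+1$.

Define
\[
  R'=\{(r,b_0,b_1)\in R\times(\C^2\setminus\{0\})\mid a_4=b_0b_1\}.
\]
The projection $R'\to R$ is smooth. Let $\Theta=\Lambda\times\C^*$ act on $R'$,
with the following characters (degree, weight):
\[
  a_i:\big(20(4-i),(k+1)(9-2i)\big),\quad f:\big(24,3(k+1)\big),\quad
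  b_0:(0,1),\quad b_1:(0,k).
\]
The quotient $Y=R'/\Theta$ is a projective threefold, and $b_0^k/b_1$ defines a
morphism $\pi:Y\to\PP^1$. We use the same letter for the maps to $\PP^1$ induced
on varieties over $Y$. All the fibers of $Y$ over $\PP^1\setminus\{0,\infty\}$ are
isomorphic to $\Phi_0$.

Suppose that $(\lambda,\rho)\in\Theta$ fixes a point of $R'$. If $b_0\neq0$, then
$\rho=1$ and $\lambda\in\mu$. If $b_0=0$, then $\rho^k=1$, and
\[
  \lambda^{20(4-i)}\rho^{9-2i}=1\qquad\text{whenever }a_i\neq0 .
\]
In particular $\lambda^{240k}=1$. For two different indices $i,i'\leq3$, the
determinant of the exponents is $20(i'-i)$, which is prime to $k$. So we again
get $\rho=1$, unless only one $a_i$ is nonzero. In that case $i\in\{0,1,3\}$ and
$f=0$. Thus the stabilizers lie in $\mu$, except over three points
$p_0,p_1,p_3\in Y$.

\pt{3.3} Choose a character $H$ of $\Theta$, divisible by $240k$, which descends
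to a very ample line bundle on $Y$. Introduce variables $y_1,y_2$, with characters
$H+(0,k/k_i)$. The character of $y_i^{k_i}$ descends to the very ample bundle
$k_iH+\pi^*\Ocal(1)$. Let $\Pi_1$ be the set of pairs
$\sigma=(\sigma_1,\sigma_2)$ of sections of these two bundles, neither of which
vanishes at any of $p_0,p_1,p_3$. For $\sigma\in\Pi_1$ put
\[
  R_\sigma=\{y_1^{k_1}=\sigma_1,\ y_2^{k_2}=\sigma_2\}\subset R'\times\C^2,
  \qquad Y_\sigma=R_\sigma/\Theta .
\]
The map $R_\sigma\to R'$ is finite and flat, of degree $k$.

All the $R_\sigma$ lie in the open set $R^+\subset R'\times\C^2$ obtained by
removing the points over $p_0,p_1,p_3$ where $y_1y_2=0$. An element fixing a point
with $y_1y_2\neq0$ has $\rho^{k_1}=\rho^{k_2}=1$, and hence $\rho=1$. So all the
stabilizers on $R^+$ lie in $\mu$. Consequently $R^+/\mu$ is a torsor under
$\Theta/\mu$ over the quasi-projective variety $Y^+=R^+/\Theta$, on which $H$ is
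ample.

Now let $\Theta$ act on $U$, $M$ and $\widetilde M$ through the homomorphism
\[
  \Theta\lra\TT,\qquad
  (\lambda,\rho)\longmapsto\big(\lambda,\ \rho^{(k+1)/n_0},\ H^{n_1},\dots,
  H^{n_4}\big),
\]
where $0\ll n_1\ll\dots\ll n_4$. By (2.1.1), the character of each parameter $c_j$
descends to a very ample line bundle on $Y^+$. For each $j$ choose a
finite-dimensional space of sections which embeds $Y^+$. Let $\Pi_2$ be the
product of these spaces, and put $\Pi=\Pi_1\times\Pi_2$. A point $(\sigma,c)$ of
$\Pi$ determines a $\Theta$-equivariant map $R_\sigma\to U$.

\pt{3.4} Let $\Xi\subset R^+\times\Pi$ be the total space of the family of the
$R_\sigma$. The evaluation map
\begin{equation*}
  \Xi/\mu\lra U/\mu \tag{3.4.1}
\end{equation*}
is smooth. Indeed, $\mu$ acts trivially on the $b_i$, the $y_i$ and the
parameters, so $R^+/\mu\to R/\mu$ is smooth. Moreover, at a given point of $R^+$
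the values of $\sigma$ and $c$ depend linearly and surjectively on $(\sigma,c)$.

It follows that
\[
  \big(\Xi/\mu\times_{U/\mu}\widetilde M\big)\big/(\Theta/\mu)
\]
is smooth. It is projective over $\Pi$. {\bf We define $X$ to be its fiber over a
general point $(\sigma,c)\in\Pi$.} By generic smoothness, $X$ is smooth and
projective, of pure dimension 3. (Connectedness is proved in (4.3).) It comes with
a generically finite morphism $\nu:X\to Y_\sigma$.

Let $\Delta\subset Y_\sigma$ be the subscheme defined by $\I$. Since (3.4.1) is
smooth and $N$ has codimension at least 3, the scheme $\Delta$ is finite and
reduced. The open set $X\setminus\nu^{-1}(\Delta)$ is dense in $X$, and
\begin{equation*}
  X\setminus\nu^{-1}(\Delta)=\widehat X/\Theta,\qquad\text{where }
  \widehat X=R_\sigma\times_UM . \tag{3.4.2}
\end{equation*}
The group $\Theta$ acts freely on $\widehat X$, because $\mu$ acts freely on $M$.

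For an integer $m$, the local sections of $\widetilde\Lcal$ with character $(1,m)$
form a line bundle $L_m$ on $X$. On the open set (3.4.2) they are just the
functions on $\widehat X$ with character $(1,m)$. We have
$L_{m+k}=L_m+\pi^*\Ocal(1)$, and
\begin{equation*}
  240\,L_m=\nu^*A_m-D. \tag{3.4.3}
\end{equation*}
Here $D$ stands for the divisor induced on $X$, and $A_m$ is the $\pi$-ample line
bundle on $Y_\sigma$ with character $(240,240m)$. On a fiber of $Y_\sigma$ over
$\PP^1\setminus\{0,\infty\}$, the bundle $A_m$ is the pull-back of $A$ from
$\Phi_0$; we denote it there simply by $A$.

\begin{Proposition}
  The set $\Delta$ does not meet the fibers over $0$ and $\infty$, and $L_m$ is
  $\pi$-ample for every $m$.
\end{Proposition}

\noindent{\bf Proof of Proposition 4.}

\pt{3.5} Fix $\sigma$, and let $\Phi$ be a fiber of $Y_\sigma\to\PP^1$. The cone
over $\Phi$ is finite over a fiber of $a_4$, and $N$ is negligible. Hence the
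pairs $(p,c)$ with $p\in\Delta$ have codimension at least 3 in $\Phi\times\Pi_2$.
Since $\dim\Phi=2$, for general $c$ the set $\Delta$ misses the fibers over $0$
and $\infty$.

Our linear systems separate points. So the triples $(p,p',c)$ with $p\neq p'$ both
in $\Delta$ have codimension at least 6 in $\Phi\times\Phi\times\Pi_2$. As $\Phi$
varies, the pairs $(p,p')$ depend on only 5 parameters. Hence, for general $c$,
\emph{each fiber contains at most one point of $\Delta$.}

\pt{3.6} {\bf Claim:} For general $(\sigma,c)$, if $p\in\Delta$ lies on the fiber
$\Phi$, then $\varepsilon(A|_\Phi,p)>2\kappa$.

\vspace{4pt}

\emph{Proof of (3.6):} We begin with a special situation. Let $\bar p\in Y$ lie
over $\PP^1\setminus\{0,\infty\}$, and identify the fiber through it with
$\Phi_0$. Let $\sigma_1,\sigma_2$ be general among the sections which vanish at
$\bar p$. Then $\sigma\in\Pi_1$. By very ampleness, $\sigma_1$ and $\sigma_2$
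generate a reduction of the maximal ideal $\MM_{\bar p}$ of the surface $\Phi_0$.
Let $p\in Y_\sigma$ be the point over $\bar p$, at which $y_1=y_2=0$. On any
branch at $p$ of a curve in $\Phi$ we have
\[
  \ord\MM_p\ \leq\ \min_i\ord y_i\ \leq\ \frac1{k_2}\min_i\ord\sigma_i
  \ =\ \frac1{k_2}\ord\MM_{\bar p}.
\]
Sum over the branches and use the projection formula. This gives
$\varepsilon(A|_\Phi,p)\geq k_2\varepsilon_0$, which is greater than $2\kappa$ by
(3.2.1).

The inequality $\varepsilon(A|_\Phi,p)>2\kappa$ is an open condition on
$(p,\sigma)$. To see this, blow up the family of surfaces $\Phi$ along the section
given by $p$, and use the openness of ampleness.

Now let $\Xi_N\subset\Xi\cap\{b_0b_1\neq0\}$ be the preimage of $N$. For the
reasons given after (3.4.1), it is an open subset of a bundle of affine spaces
over
\[
  (R'\times_RN)\times\C^2 ,
\]
where $y_1,y_2$ are the coordinates on $\C^2$. The fibers of this bundle consist
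of all $(\sigma,c)$ with prescribed values at the given point. Hence \emph{every}
irreducible component of $\Xi_N$ contains points where $y_1=y_2=0$ and $\sigma$ is
general subject to that condition. So the inequality holds on a dense open subset
of $\Xi_N/\Theta$. As $\dim\Xi_N/\Theta\leq\dim\Pi$, the complement of this subset
does not dominate $\Pi$. \qed

\pt{3.7} It remains to show that $L_m$ is ample on $\nu^{-1}(\Phi)$, for each
fiber $\Phi$. If $\Phi\cap\Delta=\emptyset$, then $\nu$ is finite over $\Phi$, and
this follows from (3.4.3).

Otherwise $\Phi\cap\Delta=\{p\}$, by (3.5). Let $E$ be an irreducible curve in
$\nu^{-1}(\Phi)$. If $\nu$ contracts $E$, then $-D\cdot E>0$. If $E$ maps with
degree $d$ onto a curve $E'$, then (3.1.1) and (3.6) give
\[
  2D\cdot E\ \leq\ 2\kappa\,d\,\mult_pE'\ \leq\ d\,(A\cdot E')=\nu^*A\cdot E .
\]
Thus $\nu^*A-2D$ is nef on $\nu^{-1}(\Phi)$. Since $-D$ is $\nu$-ample,
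$\nu^*A-\epsilon D$ is ample there for small $\epsilon>0$. The class $\nu^*A-D$
lies strictly between these two, so it is ample. By (3.4.3), Proposition 4 is
proved. \qed


\section{A tangent direction which is not separated}

{\bf (4.1)} Since $k$ is odd, we can choose $m$ with
\begin{equation*}
  4m\equiv1\pmod k . \tag{4.1.1}
\end{equation*}
Put $L=L_m$. Recall that $p_0\in Y$ is the image of the point
\[
  r_0\in R':\qquad a_0=b_1=1,\quad a_1=\dots=a_4=f=b_0=0 .
\]
In particular $\pi(p_0)=0$.

\begin{Proposition}
  There is exactly one point $x\in X$ over $p_0$, and $X$ is connected. There is a
  nonzero vector $\vv\in T_xX$ with the following property: a section of $K_X+4L$
  over a neighborhood of $0\in\PP^1$ which vanishes at $x$ has zero derivative
  along $\vv$.
\end{Proposition}

\noindent{\bf Proof of Proposition 5.}

\pt{4.2} We work over a neighborhood of $0\in\PP^1$ which avoids $\pi(\Delta)$;
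this is possible by Proposition 4. Let $\Rcal'=\Rcal\times_RR'$, a smooth orbifold
of dimension 5. By Proposition 3 and (3.4.2), we have a $\Theta$-equivariant
finite flat morphism
\[
  \tau:\widehat X\lra\Rcal',\qquad\deg\tau=9600\,k .
\]

The variety $R'$ is open in the complete intersection $I=f^5-J=0$ in $\C^7$, where
the coordinates are $a_0,\dots,a_3,f,b_0,b_1$. The Poincar\'e residue is a nowhere
vanishing $5$-form $\omega$ on the smooth part of $R'$, and hence on $\Rcal'$. Its
degree is
\[
  (80+60+40+20+24)-(80+120)=24,
\]
and its weight is $(k+1)(9+7+5+3+3+1-10-15)=3(k+1)$.

Since $\widehat X\to X$ is a torsor under the torus $\Theta$, a section of $K_X+4L$
is the same thing as a $5$-form $\theta$ on $\widehat X$ with character $(4,4m)$.

\vspace{4pt}

{\bf (4.2.1) Claim:} $\Tr_\tau\theta=0$ for every such $\theta$.

\vspace{4pt}

\emph{Proof of (4.2.1):} Write $\Tr_\tau\theta=\phi\,\omega$. Then $\phi$ is a
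regular function of degree $4-24=-20$, so $a_3\phi$ is $\Lambda$-invariant. For
fixed $(b_0,b_1)$ it is a function on a connected projective surface, by (1.1),
and it vanishes on the curve $a_3=0$. Hence $a_3\phi=0$, and $\phi=0$. \qed

\pt{4.3} The stabilizer of $r_0$ in $\Theta$ is
\[
  \Theta_0=\{(\lambda,\rho)\mid\rho^k=1,\ \lambda^{80}\rho^9=1\},
\]
which has order $80k$. The point $r_0$ lies over $\ell$. So the local group
$\widehat G$ of $[\Rcal'/\Theta]$ at $p_0$ is an extension of $\Theta_0$ by
$\Gamma$, and
\[
  |\widehat G|=120\cdot80k=9600\,k=\deg\tau .
\]
Let $\Omega$ be a small analytic orbifold chart of $\Rcal'$, centered at $r_0$ and
stable under $\widehat G$. The quotient stack $[\widehat X/\Theta]$ is a variety,
so $\widehat G$ acts freely on the fiber of $\tau$ over the center of $\Omega$.
That fiber has length $|\widehat G|$. It is therefore reduced, and is a single
orbit.

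Thus $\tau$ is a trivial covering over $\Omega$, and $\widehat G$ permutes its
sheets simply transitively. In particular exactly one point $x\in X$ lies over
$p_0$. Every connected component of $X$ maps onto $Y$, by (3.4.2) and flatness, so
$X$ is connected.

\pt{4.4} Choose one sheet, identify it with $\Omega$, and write
$\theta=\phi_1\omega$ on it. The quotient $\theta/\omega$ has character
$(-20,\ 4m-3(k+1))$. The function $h=a_1/a_0$ has character $(-20,\ -2(k+1))$. By
(4.1.1) these characters agree on $\Theta_0$. Let $\chi$ be the resulting
character of $\widehat G$.

The trace is the sum over the sheets, so (4.2.1) reads
\begin{equation*}
  \sum_{\gamma\in\widehat G}\chi(\gamma)^{-1}\,\gamma^*\phi_1=0 . \tag{4.4.1}
\end{equation*}
Lift the vector field $\partial$ to $\Omega$, by setting $\partial b_1=0$ and
$\partial b_0=4a_3/b_1$. It is homogeneous and $\Gamma$-invariant, and
$\partial h=1$. Hence
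\[
  \partial(\gamma^*\phi_1)=\chi(\gamma)\,\gamma^*(\partial\phi_1)
  \qquad\text{for all }\gamma\in\widehat G .
\]
Apply $\partial$ to (4.4.1), and evaluate at the center of $\Omega$. All the terms
become equal, and we get
\begin{equation*}
  (\partial\phi_1)(r_0)=0 . \tag{4.4.2}
\end{equation*}

Let $\vv\in T_xX$ be the image of $\partial$. It is not zero, because $h$ vanishes
along the $\Theta$-orbit of $r_0$, while $\partial h=1$. If the section $\theta$
vanishes at $x$, then (4.4.2) says that its derivative along $\vv$ is zero. This
proves Proposition 5, and with it Theorem 1. \qed

\begin{Remark}
  The fiber of $X$ over $0$ is $kS$, where $S=\{b_0=0\}$. Computing on the
  weighted complete intersection, we find
  \[
    L^2\cdot S=9600\cdot\frac{80\cdot120}{80\cdot60\cdot40\cdot20\cdot24}=1 .
  \]
  So the degree one which Conjecture B excludes for $X$ itself reappears on a
  surface through $x$, and no lower bound on $L^3$ can detect it.
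\end{Remark}


\begin{thebibliography}{GZZ}

\bibitem[AS]{as} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point
  separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem[BG]{bg} S. Bloch and D. Gieseker, \emph{The positivity of the Chern
  classes of an ample vector bundle}, Invent. Math. \textbf{12} (1971), 112--117.

\bibitem[Cat]{cat} F. Catanese, \emph{Babbage's conjecture, contact of surfaces,
  symmetric determinantal varieties and applications}, Invent. Math. \textbf{63}
  (1981), 433--465.

\bibitem[CP]{cp} F. Caucci and J. Park, \emph{Counterexamples to Mukai's
  conjecture on syzygies of algebraic varieties}, arXiv:2612.39869.

\bibitem[EL]{el} L. Ein and R. Lazarsfeld, \emph{Global generation of
  pluricanonical and adjoint linear series on smooth projective threefolds},
  J. Amer. Math. Soc. \textbf{6} (1993), 875--903.

\bibitem[F1]{f1} T. Fujita, \emph{On polarized manifolds whose adjoint bundles
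  are not semipositive}, Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math.
  \textbf{10} (1987), 167--178.

\bibitem[F2]{f2} T. Fujita, \emph{Remarks on Ein--Lazarsfeld criterion of
  spannedness of adjoint bundles of polarized threefolds}, arXiv:alg-geom/9311013.

\bibitem[F3]{f3} T. Fujita, \emph{Towards a separation theorem of points by
  adjoint linear systems on polarized threefolds}, arXiv:alg-geom/9411001.

\bibitem[GL]{gl} L. Ghidelli and J. Lacini, \emph{Logarithmic bounds on Fujita's
  conjecture}, arXiv:2107.11705.

\bibitem[GH]{gh} P. Griffiths and J. Harris, \emph{Residues and zero-cycles on
  algebraic varieties}, Ann. of Math. \textbf{108} (1978), 461--505.

\bibitem[GZZ]{gzz} Y. Gu, L. Zhang and Y. Zhang, \emph{Counterexamples to Fujita's
  conjecture on surfaces in positive characteristic}, Adv. Math. \textbf{400}
  (2022).

\bibitem[Han]{han} J. Han, \emph{A linear bound for Fujita's freeness conjecture},
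  arXiv:2609.01574.

\bibitem[Kaw]{kaw} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds
  and 4-folds}, Math. Ann. \textbf{308} (1997), 491--505.

\bibitem[Kle]{kle} F. Klein, \emph{Vorlesungen \"uber das Ikosaeder und die
  Aufl\"osung der Gleichungen vom f\"unften Grade}, Teubner, Leipzig, 1884.

\bibitem[Kol]{kol} J. Koll\'ar, \emph{Lectures on resolution of singularities},
  Ann. of Math. Studies \textbf{166}, Princeton Univ. Press, 2007.

\bibitem[KV]{kv} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford
  stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36}
  (2004), 188--192.

\bibitem[Laz]{laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I},
  Springer, 2004.

\bibitem[Ma]{mas} V. Ma\c{s}ek, \emph{Very ampleness of adjoint linear systems on
  smooth surfaces with boundary}, arXiv:alg-geom/9709020.

\bibitem[MU]{mu} S. Mukai and H. Umemura, \emph{Minimal rational threefolds},
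  Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. \textbf{1016},
  Springer, 1983, 490--518.

\bibitem[OAI]{oai} OpenAI, \emph{Fujita's freeness conjecture}, preprint,
  September 2026, \texttt{github.com/openai/math}.

\bibitem[Rei]{rei} I. Reider, \emph{Vector bundles of rank 2 and linear systems on
  algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem[Siu]{siu} Y.-T. Siu, \emph{Very ampleness part of Fujita conjecture and
  multiplier ideal sheaves of higher order}, lecture at Cetraro, July 2024.

\bibitem[YZ]{yz} F. Ye and Z. Zhu, \emph{On Fujita's freeness conjecture in
  dimension 5}, Adv. Math. \textbf{371} (2020).

\end{thebibliography}

\end{document}
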